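\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}\newcommand{\FF}{\mathcal F}\newcommand{\CC}{\mathcal C}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diag}{diag}

\title[Exponential drift without independence]{Exponential drift without independence,
Hecke correspondences, and the mixed Littlewood problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

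\begin{abstract}
Let $\mu$ be an invariant measure for the geodesic flow of the modular surface, whose ergodic components have positive entropy. We prove that the invariant lifts of $\mu$ to Hecke correspondences of large degree, however they are chosen, converge to the product of $\mu$ with the Haar measure. The same holds in every simple Lie group when the conditional measures of $\mu$ on unstable leaves give no mass to algebraic subsets.

We deduce that $\liminf_q q\|qn\alpha\|$ tends to $0$ as $n\to\infty$, for all $\alpha$ outside a set of Hausdorff dimension zero. This one set contains the possible exceptions to the mixed Littlewood conjecture for all pseudo-absolute values.
\end{abstract}
\maketitle

\section{Introduction}

This paper extends the exponential drift of Benoist and Quint \cite{BQ} to walks whose steps may depend on their position, and uses it to turn a rigidity theorem for measures of positive entropy into a mixing theorem.

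\subsection{Motivation and main results}

The main case is the following.

\begin{thm}\label{t:sl2}
Let $G=\SL_2(\R)$ and $a=\diag(e^{1/2},e^{-1/2})$. Let $\Lambda$ be a lattice in $G$ and $m$ the Haar probability measure on $X=G/\Lambda$. Let $\mu$ be an $a$-invariant probability measure on $X$, almost all of whose ergodic components have positive entropy. Let $Y_1,Y_2,\dots$ be distinct Hecke correspondences, and let $\mu_j$ be any $a$-invariant probability measure on $Y_j$ with first marginal $\mu$. Then $\mu_j\to\mu\otimes m$ in the weak-* topology.
\end{thm}

Here $G$ acts diagonally on $X\times X$. A \emph{Hecke correspondence} is an orbit $G\cdot(\Lambda,\gamma\Lambda)$, where $\gamma\Lambda\gamma^{-1}$ is commensurable with $\Lambda$. It is a finite cover of $X$, and its fiber over $x$ is the set of Hecke neighbors of $x$.

When $\mu_j$ gives the same weight to all the neighbors, the conclusion is the equidistribution of Hecke points \cite{COU}, \cite[Cor.~1.2(c)]{BQ}. In Theorem \ref{t:sl2} the measure $\mu_j$ may select a single neighbor. Some assumption on $\mu$ is then needed, since a closed geodesic on the modular surface is a Hecke neighbor of itself in infinitely many ways.

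In adelic terms, positive entropy forces mixing.

\begin{cor}\label{c:adelic}
Let $\mu$ be an $a$-invariant probability measure on $Z=\SL_2(\A)/\SL_2(\Q)$, almost all of whose ergodic components have positive entropy. Let $m_Z$ be the Haar probability measure. For all $\varphi,\psi\in C_c(Z)$,
$$\int\psi(z)\varphi(hz)\,d\mu(z)\longrightarrow\mu(\psi)\,m_Z(\varphi)\qquad\text{as }h\to\infty\text{ in }\SL_2(\A_f).$$
In particular $h_*\mu\to m_Z$.
\end{cor}

The closest earlier result is Lindenstrauss's theorem \cite{L}: if such a measure is also invariant, or recurrent, under a group such as $\SL_2(\Q_p)$, it is invariant under $\SL_2(\R)$. Corollary \ref{c:adelic} assumes no second symmetry, and it has no exceptional sequence of translates. On the circle, Johnson and Rudolph \cite{JR} showed that a $\times p$-invariant ergodic measure of positive entropy equidistributes under $\times q^n$ along a set of $n$ of density one, for $p$ and $q$ multiplicatively independent. There, exceptional sequences of multipliers do exist, for instance the powers of $p$.

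For $\alpha$ irrational, set $c(\alpha)=\liminf_{q\to\infty}q\|q\alpha\|$, where $\|\cdot\|$ is the distance to $\Z$. Let $\mathcal E$ be the set of irrationals whose partial quotients are bounded and form only $e^{o(k)}$ distinct blocks of length $k$. A \emph{pseudo-absolute value} is given by an increasing sequence $D=(n_k)$, with $n_0=1$ and $n_k\mid n_{k+1}$, through the formula $|q|_D=\inf\{1/n_k: n_k\mid q\}$.

\begin{cor}\label{c:dioph}
The set $\mathcal E$ has Hausdorff dimension zero. Let $\alpha\notin\mathcal E$ be irrational, and consider the numbers $\beta=(p\alpha+r)/s$ with $p,s\ge1$ and $\gcd(p,r,s)=1$.
\begin{itemize}
\item[a)] One has $c(\beta)\to0$ as $ps\to\infty$. In particular $c(n\alpha)\to0$ as $n\to\infty$.
\item[b)] If $c(\alpha)>0$, any given finite word of positive integers occurs infinitely often in the continued fraction of $\beta$, once $ps$ is large enough.
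\item[c)] For every pseudo-absolute value, $\liminf_{q\to\infty}q\,|q|_D\,\|q\alpha\|=0$.
\end{itemize}
\end{cor}

De Mathan and Teuli\'e \cite{dMT} conjectured that c) holds for all $\alpha$. For the $p$-adic absolute value, Einsiedler and Kleinbock \cite{EK} proved that the exceptions have dimension zero, and Badziahin, Bugeaud, Einsiedler and Kleinbock \cite{BBEK} proved that they lie in $\mathcal E$. These proofs use the action of one fixed Hecke element, which a general $D$ does not provide. To our knowledge, c) is new for general $D$, and the convergence in a) is new even along $n=2^k$. Einsiedler, Fishman and Shapira \cite{EFS} proved that $\inf_n c(n\alpha)=0$ for every $\alpha$. Quadratic irrationals do not satisfy the first assertion of a); see \cite{McM}.

Theorem \ref{t:sl2} is a special case of a statement about all simple groups. Let $G$ be a connected, noncompact, almost simple real Lie group with finite center. Let $a=\exp H$, where $\operatorname{ad}H$ is nonzero and diagonalizable over $\R$, and let $U$ be the horospherical subgroup expanded by $a$. Let $\Gamma$ be a discrete subgroup of $G$. In a flow box for the $U$-orbits of $G/\Gamma$, each plaque is identified with an open subset of $U$. We call a measure on $G/\Gamma$ \emph{non-degenerate} if, in every flow box, almost all its conditional measures on plaques give zero mass to every proper algebraic subset of $U$.

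\begin{thm}\label{t:main}
Let $\Lambda$ be a lattice in $G$ and $m$ the Haar probability measure on $X=G/\Lambda$. Let $\mu$ be a non-degenerate $a$-invariant probability measure on $G/\Gamma$. Let $\mu_j$ be $a$-invariant probability measures on $G/\Gamma\times X$ with first marginal $\mu$, carried by distinct $G$-orbits $Y_j$. Then $\mu_j\to\mu\otimes m$.
\end{thm}

A finite $\Gamma$-orbit in $X$ defines such an orbit $Y_j$. So, when $G/\Gamma$ carries a measure $\mu$ as above, Theorem \ref{t:main} refines the equidistribution of finite orbits proved in \cite{BQ}.

These results have limits. They come with no rate. They say nothing in zero entropy, so they do not settle the conjecture of de Mathan and Teuli\'e. For general $G$ we assume more than positive entropy, and some further assumption is necessary: $\mu$ could live on a closed orbit of a subgroup that commutes with infinitely many Hecke elements.

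\subsection{Strategy}

We perturb an $a$-orbit by a small random element of $U$. The perturbed orbit is a walk with steps in $aU$. Its steps are far from independent, and the law of each step depends on the current position. Non-degeneracy of $\mu$ says that enough randomness is left once the whole past is known. This construction is close to the leafwise Markov chain of Solan \cite{So}.

The measures $\mu_j$ give infinitely many distinct trajectories in $X$, all driven by the same steps. Knowing them gives no additional information on the future steps. A weak limit of the Dirac masses along these trajectories is a random measure $\nu_\omega$ that moves with the walk. It replaces the second group action of \cite{L}, and it plays the part of the limit measures $\nu_b$ of \cite{BQ}.

We show that $\nu_\omega$ is a probability measure without atoms. For this we adapt the recurrence estimates of \cite{EMM,EM,BQ}, with constants that depend on the law of the walk and not on the trajectory.

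We then show that $\nu_\omega=m$ by the exponential drift. In \cite{BQ}, the past may be resampled from any time, because the steps are independent. The later work on random walks in \cite{EsL,BH} also has independent steps. Here only most times are usable, and the time we need is dictated by a pair of nearby points. We therefore move the pair along its orbit until that time becomes usable. This device comes from Lindenstrauss's low entropy method \cite[\S7]{L}; similar adjustments of time appear in \cite{EsL,BRH}. Ratner's theorem ends the proof, as it does in \cite{BQ}.

\subsection{Structure of the paper}

Chapter \ref{s:walks} defines walks with memory and studies their linear actions. Chapter \ref{s:drift} classifies the non-atomic random measures that move with such a walk. Chapter \ref{s:rec} proves the recurrence estimates and deduces that distinct trajectories equidistribute. Chapter \ref{s:meas} builds a walk from an invariant measure and proves the two theorems. Chapter \ref{s:app} proves the corollaries.

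\section{Walks with memory}\label{s:walks}

\emph{We introduce the random processes used in the paper and show that they expand vectors.}

\subsection{Notation}

Until the end of Chapter \ref{s:meas}, $G$, $a=\exp H$, $U$, $\Lambda$, $X$ and $m$ are as in Theorem \ref{t:main}. Let $\g$ be the Lie algebra of $G$ and $d$ its dimension.

A finite-dimensional real representation $E$ of $G$ is the sum of the eigenspaces $E_\chi$ of $H$. We call the real numbers $\chi$ its weights, and we choose Euclidean norms for which these spaces are orthogonal. On $\g$ we take a norm invariant under a maximal compact subgroup. We write $gw$ for $\Ad(g)w$, and $\|g\|$ for the larger of the norms of $\Ad(g)$ and $\Ad(g^{-1})$. The right-invariant Riemannian metric of $G$ induces a distance on $X$ such that $\dist(gx,gx')\le\|g\|\dist(x,x')$.

Let $\lambda>0$ be the largest weight of $\g$, and set $V=\g_\lambda$. Fix $b\in(0,1]$ such that all the other weights lie in $[-\lambda,(1-b)\lambda]$. The group $U$ acts trivially on $V$, so each element of $aU$ acts on $V$ as the scalar $e^\lambda$.

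\subsection{The walk and its fibered system}

\emph{We define the walk and compute conditional probabilities with respect to its past.}

\begin{dfn}
A \emph{walk with memory} consists of a standard probability space $(\Omega,\PP)$, an invertible measure preserving map $T$, a $\sigma$-algebra $\FF$ and a bounded measurable map $\xi:\Omega\to U$. We require that $\FF_n=T^{-n}\FF$ increases with $n\in\Z$, and that the step
$$g=(\xi\circ T)^{-1}a\,\xi$$
is $\FF_1$-measurable. The walk is \emph{non-degenerate} if the conditional law $\theta_\omega$ of $\xi$ given $\FF$ almost surely gives zero mass to every proper algebraic subset of $U$.
\end{dfn}

One should think of $\FF$ as the past and of $\xi$ as the direction in which the walk will go. Set $\xi_n=\xi\circ T^n$. For $k\le n$, the product of the steps between times $k$ and $n$ is the $\FF_n$-measurable map
\begin{equation}\label{e:cocycle}
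g_{k,n}=\xi_n^{-1}a^{n-k}\xi_k .
\end{equation}

A \emph{trajectory} in a $G$-space is an $\FF$-measurable map $x$ to that space such that $x\circ T=gx$. An \emph{adapted family} is an $\FF$-measurable family $(\nu_\omega)$ of probability measures on $X$ such that $\nu_{T\omega}=g(\omega)_*\nu_\omega$. Given an adapted family, we set
$$\hat\Omega=\Omega\times X,\quad \hat\PP=\int\delta_\omega\otimes\nu_\omega\,d\PP(\omega),\quad \hat T(\omega,x)=(T\omega,g(\omega)x),\quad\hat\FF=\FF\otimes\mathcal B(X).$$
For $n\ge0$, let $\PP^n_\omega$ be the conditional probabilities of $\PP$ given $\FF_{-n}$. For $z=(\omega,x)$ and $\omega'\in\Omega$, set
$$z_n(\omega')=\bigl(\omega',\,g_{-n,0}(\omega')\,g_{-n,0}(\omega)^{-1}x\bigr).$$
This point is obtained by undoing the last $n$ steps of $\omega$ and applying those of $\omega'$.

\begin{lem}\label{l:fibered}
The system $(\hat\Omega,\hat\PP,\hat T,\hat\FF,\xi)$ is a walk with memory, with the same laws $\theta_\omega$. For almost every $z=(\omega,x)$, the conditional probability of $\hat\PP$ given $\hat\FF_{-n}$ at $z$ is the image of $\PP^n_\omega$ under $\omega'\mapsto z_n(\omega')$.
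\end{lem}

\begin{proof}
The map $\hat T$ preserves $\hat\PP$ because the family is adapted. Since $g$ is $\FF_1$-measurable, $\hat\FF_1=\FF_1\otimes\mathcal B(X)$ contains $\hat\FF$.

The $\sigma$-algebra $\hat\FF_{-n}$ is generated by $\FF_{-n}$ and $x_{-n}=g_{-n,0}^{-1}x$. Given $\omega$, the point $x_{-n}$ has law $\nu_{T^{-n}\omega}$, which is $\FF_{-n}$-measurable. Hence $\omega$ and $x_{-n}$ are independent given $\FF_{-n}$. This proves the formula. The case $n=0$ shows that $\theta_\omega$ is unchanged.
\end{proof}

\subsection{Expansion of vectors}

\emph{A vector that depends only on the past is expanded by the future.}

From here until the end of Chapter \ref{s:rec}, we fix a non-degenerate walk with memory.

\begin{lem}\label{l:poly}
Let $E$ be a representation of $G$ and $p$ the projection onto the sum of the spaces $E_\chi$ with $\chi>0$. Alternatively, let $E=\g$ and let $p$ be the projection onto $V$.
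\begin{itemize}
\item[a)] If $v\in E$ is not fixed by $G$, the polynomial map $u\mapsto p(uv)$ on $U$ is nonzero.
\item[b)] Let $\CC\subset E$ be a closed cone containing no nonzero fixed vector. For each $\varepsilon>0$ there are $c>0$ and $\Omega'\in\FF$ with $\PP(\Omega')>1-\varepsilon$ such that
$$\theta_\omega\{u:\|p(uv)\|<c\|v\|\}\le\varepsilon\qquad\text{for all }\omega\in\Omega',\ v\in\CC.$$
\end{itemize}
\end{lem}

\begin{proof}
a) Let $P^-$ be the connected subgroup with Lie algebra $\bigoplus_{\chi\le0}\g_\chi$. It preserves $\ker p$, and $P^-U$ is a neighborhood of the identity. So if $p(Uv)=0$, then by analyticity the subrepresentation $E'$ generated by $v$ lies in $\ker p$.

In the second case this is impossible, since $E'=\g$. In the first case $E'$ has no positive weight. As $H$ has trace zero on $E'$, it acts by zero there. Since $\g$ is simple, $G$ acts trivially on $E'$, a contradiction.

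b) For fixed $\omega$, consider the supremum over $v\in\CC$ of the left side. We claim that it tends to $0$ with $c$. Otherwise there are unit vectors $v_i\to v$ in $\CC$ and numbers $c_i\to0$ for which the left side stays above some $\delta>0$. Then $\theta_\omega\{u:p(uv)=0\}\ge\delta$, which a) and non-degeneracy forbid. The supremum may be taken over a countable dense subset of $\CC$, so it is $\FF$-measurable. The assertion follows.
\end{proof}

\begin{cor}\label{c:expand}
Let $E$ and $\CC$ be as above.
\begin{itemize}
\item[a)] There is $\kappa>0$ with the following property. For each $\varepsilon>0$ and all large $n$, every $\FF$-measurable map $v:\Omega\to\CC$ satisfies $\|g_{0,n}v\|\ge e^{\kappa n}\|v\|$ outside a set of measure $\varepsilon$.
\item[b)] A trajectory in $E$ almost surely takes its values among the fixed vectors of $G$.
\end{itemize}
\end{cor}

\begin{proof}
Let $2\kappa$ be the least positive weight of $E$, and $p$ the projection onto the positive weights. Since $\xi$ is bounded, \eqref{e:cocycle} gives $\|g_{0,n}v\|\ge C^{-1}e^{2\kappa n}\|p(\xi v)\|$ for some constant $C$. Thus a) follows from Lemma \ref{l:poly}(b).

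If $v$ is a trajectory, then $p(\xi v)\ne0$ at almost every point where $v$ is not fixed. At such points $\|v\circ T^n\|\to\infty$. By Poincar\'e recurrence they form a null set.
\end{proof}

\section{The exponential drift}\label{s:drift}

\emph{This chapter proves the following classification.}

\begin{thm}\label{t:class}
Let $(\nu_\omega)$ be an adapted family. If $\nu_\omega$ is almost surely non-atomic, then $\nu_\omega=m$ almost surely.
\end{thm}

We fix such a family and work in $\hat\Omega$.

\subsection{Conditional measures along $V$}

\emph{We define the function to which the drift will be applied.}

\begin{lem}\label{l:noleaf}
For almost every $(\omega,x)$, one has $\nu_\omega(\exp(V)x)=0$.
\end{lem}

\begin{proof}
The measure $\int\delta_\omega\otimes\nu_\omega\otimes\nu_\omega\,d\PP$ is invariant under $(\omega,x,x')\mapsto(T\omega,gx,gx')$. The function $\dist(x,x')$ is positive almost everywhere for this measure. If $x'=\exp(v)x$ with $v\in V$, its value at time $-n$ is at most $e^{-\lambda n}\|v\|$. By Poincar\'e recurrence, these triples form a null set.
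\end{proof}

The group $V$ acts on $\hat\Omega$ by $v\cdot(\omega,x)=(\omega,\exp(v)x)$, with discrete stabilizers. Let $\sigma(z)$ be the conditional measure of $\hat\PP$ along this action. It is a nonzero Radon measure on $V$, defined up to a positive factor. At $z=(\omega,x)$ it is also the conditional measure of $\nu_\omega$ along $\exp V$ at $x$.

Write $t_v$ for translation by $v$, and $\simeq$ for proportionality. We use two facts from \cite[Prop.~4.2 and 4.3]{BQ}.
\begin{itemize}
\item[(C1)] There is a Borel set $\hat\Omega_1$ of full measure such that $\sigma(z)\simeq t_{v*}\sigma(v\cdot z)$ whenever $z$ and $v\cdot z$ lie in $\hat\Omega_1$.
\item[(C2)] Let $V_z$ be the identity component of the stabilizer of $\sigma(z)$ in $V$. In the disintegration of $\nu_\omega$ along $x\mapsto V_{(\omega,x)}$, almost every conditional probability is invariant under the corresponding subspace.
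\end{itemize}

The map $\sigma$ is $\hat\FF$-measurable. Moreover $\hat T(v\cdot z)=(e^\lambda v)\cdot\hat Tz$, so that
\begin{equation}\label{e:scale}
\sigma\circ\hat T\simeq(e^{\lambda})_*\sigma .
\end{equation}
Hence $\sigma$ is $\hat\FF_{-n}$-measurable for every $n$. We introduce the closed subgroup
$$J(z)=\{v\in V:\ t_{v*}\sigma(z)\simeq\sigma(z)\}.$$
It satisfies $J\circ\hat T=e^\lambda J$.

\subsection{The drift}

\emph{We compare $\sigma$ at two nearby points, after resampling their past from a well chosen time.}

\begin{prop}\label{p:drift}
One has $J(z)\neq\{0\}$ for almost every $z$.
\end{prop}

\begin{proof}
Suppose that the invariant set $\hat\Omega_0=\{J=0\}$ has positive measure. Let $\PP'$ be $\hat\PP$ conditioned on it. Since $\hat\Omega_0$ belongs to each $\hat\FF_{-n}$, Lemma \ref{l:fibered} also describes the conditional probabilities of $\PP'$. Set $\delta=b/30$.

\smallskip
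\emph{Step 1: good points.} Give $\Omega$ and the range of $\sigma$ Polish topologies that generate their Borel structures. By Lusin's theorem there is a compact set $K\subset\hat\Omega_0\cap\hat\Omega_1$, with $\PP'(K)>1-\delta/100$, on which $\sigma$ is continuous.

Let $L$ be the set of points $z=(\omega,x)\in K$ such that, for every $k\ge0$:
\begin{itemize}
\item[(i)] $\PP^k_\omega\{\omega':\ z_k(\omega')\in K\text{ and }\sigma(z_k(\omega'))\simeq\sigma(z)\}\ge9/10$;
\item[(ii)] under $\PP^k_\omega$, the map $\xi_{-k}$ has law $\theta_{T^{-k}\omega}$.
\end{itemize}
Condition (ii) holds almost everywhere. Since $\sigma$ is $\hat\FF_{-k}$-measurable, the left side of (i) is almost everywhere equal to $\EE(1_K\mid\hat\FF_{-k})(z)$. Doob's maximal inequality therefore gives $\PP'(L)>1-11\delta/100$.

Let $p$ be the projection of $\g$ onto $V$. By Lemma \ref{l:poly}(b), there are $c>0$ and a subset $L'\subset L$, with $\PP'(L')>1-\delta/2$, such that for $(\omega,x)\in L'$:
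\begin{itemize}
\item[(iii)] $\theta_\omega\{u:\|p(uw)\|\ge c\|w\|\}\ge9/10$ for all $w\in\g$.
\end{itemize}

Let $M$ be the set of $z$ such that, for every $N\ge1$, at most $\delta N$ of the points $\hat T^{-k}z$, $0\le k<N$, lie outside $L'$. The maximal ergodic inequality gives $\PP'(M)>1/2$.

For almost every $(\omega,x)\in M$, each neighborhood of $x$ meets the fiber of $M$ over $\omega$ in a set of positive $\nu_\omega$-measure. By Lemma \ref{l:noleaf}, we can thus fix $(\omega,x)\in M$ for which there are arbitrarily small vectors $w\in\g\smallsetminus V$ with $(\omega,\exp(w)x)\in M$. In what follows $w$ tends to $0$ along such vectors, and the implied constants do not depend on $w$.

\smallskip
\emph{Step 2: choice of two times.} Set $w'=\xi(\omega)w$, which is not in $V$. Set $w_{-k}=g_{-k,0}(\omega)^{-1}w$, the displacement between the two points at time $-k$. By \eqref{e:cocycle},
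$$\|w_{-k}\|\asymp\|a^{-k}w'\|.$$
For $t\ge0$, define
$$h(t)=\lambda^{-1}\max_{\chi<\lambda}\bigl((\lambda-\chi)t+\log\|w'_\chi\|\bigr),\qquad D=-h(0).$$
The function $h$ is piecewise linear with slopes in $[b,2]$, and $D\to\infty$ as $w\to0$. Hence $I=\{t:0\le h(t)\le D/2\}$ is an interval of length at least $D/4$, contained in $[0,3D/(2b)]$.

For an integer $n\in I$, set $s=\lfloor h(n)\rfloor$. We claim that
\begin{equation}\label{e:times}
n-s\ge D/4,\qquad e^{\lambda(n-s)}\|w_{-n}\|\asymp1,\qquad \|w_{-s}\|\ll\|w\|+e^{-\lambda D/2}.
\end{equation}
The first bound holds because $s\le 2n-D$ and $s\le D/2$. For the second, note that
$$e^{\lambda n}\|a^{-n}w'\|\asymp\max\bigl(e^{\lambda h(n)},\|w'_\lambda\|\bigr),$$
and that the maximum is $e^{\lambda h(n)}$ because $h(n)\ge0$ and $w'$ is small. For the third, $a^{-s}$ contracts $w'_\lambda$, and each other component of $a^{-s}w'$ has norm at most $e^{\lambda s-\lambda D}$.

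We now choose $n$ so that the three points
$$\hat T^{-n}(\omega,x),\qquad z=\hat T^{-s}(\omega,x),\qquad z'=\hat T^{-s}(\omega,\exp(w)x)$$
lie in $L'$. For large $D$, the definition of $M$ shows that the first condition excludes at most $2\delta D/b$ values of $n$. The other two exclude at most $2\delta D$ values of $s$, and each value of $s$ comes from at most $2/b$ values of $n$. In total at most $6\delta D/b=D/5$ integers are excluded. Since $I$ contains at least $D/4-1$ integers, a choice exists.

\smallskip
\emph{Step 3: resampling.} Set $k=n-s$. The points $z$ and $z'$ have the same first coordinate $\eta=T^{-s}\omega$, and $T^{-k}\eta=T^{-n}\omega$. Apply (i) at $z$ and at $z'$, (ii) at $z$, and (iii) at $\hat T^{-n}(\omega,x)$. With $\PP^k_\eta$-probability at least $7/10$, a point $\eta'$ satisfies all of the following:
\begin{gather}
z_k(\eta')\in K,\quad z'_k(\eta')\in K,\quad \sigma(z_k(\eta'))\simeq\sigma(z),\quad\sigma(z'_k(\eta'))\simeq\sigma(z'),\label{e:inK}\\
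\|p(\xi_{-k}(\eta')w_{-n})\|\ge c\|w_{-n}\|.\label{e:top}
\end{gather}
Fix such an $\eta'$, and write $z_k(\eta')=(\eta',y)$. Then $z'_k(\eta')=(\eta',\exp(v)y)$, where the drift vector is
$$v=g_{-k,0}(\eta')w_{-n}=\xi(\eta')^{-1}a^k\,\xi_{-k}(\eta')w_{-n}.$$
Since $U$ fixes $V$ pointwise and $\xi$ is bounded,
$$v=e^{\lambda k}\,p(\xi_{-k}(\eta')w_{-n})+O\bigl(e^{(1-b)\lambda k}\|w_{-n}\|\bigr).$$
By \eqref{e:times} and \eqref{e:top}, the first term lies in $V$ and has norm $\asymp1$, while the second is $O(e^{-b\lambda D/4})$.

\smallskip
\emph{Step 4: passing to the limit.} Let $w\to0$. Along a subsequence, $(\eta',y)$ converges to some $z_*\in K$, and $v$ converges to some nonzero $v_*\in V$. Then $v_*\cdot z_*\in K$ by \eqref{e:inK}.

By \eqref{e:times}, the distance between $z$ and $z'$ tends to $0$. Both points lie in $K$, where $\sigma$ is uniformly continuous. So \eqref{e:inK} gives $\sigma(v_*\cdot z_*)\simeq\sigma(z_*)$. By (C1), $v_*$ belongs to $J(z_*)$. This contradicts $K\subset\hat\Omega_0$.
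\end{proof}

\subsection{From conditional measures to the Haar measure}

\emph{The end of the proof follows \cite[\S7.2--8.1]{BQ}.}

\begin{proof}[Proof of Theorem \ref{t:class}]
Let $J^0$ be the identity component of $J$. The distance from $J^0$ to $J\smallsetminus J^0$ is positive, and it is multiplied by $e^\lambda$ under $\hat T$. By Poincar\'e recurrence it is almost surely infinite. Thus $J$ is a nonzero linear subspace and $J\circ\hat T=J$.

For $v\in J$ we have $t_{v*}\sigma=e^{\ell(v)}\sigma$, where $\ell$ is a linear form. By \eqref{e:scale}, $\ell\circ\hat T=e^{-\lambda}\ell$. Recurrence gives $\ell=0$. Hence $J(z)=V_z$.

By (C2) and the pointwise ergodic theorem, for almost every $z=(\omega,x)$ the averages of $\delta_{\exp(v)x}$ over large centered balls of $J(z)$ converge. Their limit $\zeta(z)$ is a probability measure on $X$, invariant and ergodic under $\exp J(z)$, and
$$\nu_\omega=\int\zeta(\omega,x)\,d\nu_\omega(x).$$
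By construction $\zeta$ is $\hat\FF$-measurable and $\zeta\circ\hat T=g_*\zeta$.

By Ratner's theorem \cite{R}, $\zeta(z)$ is the invariant probability measure on one closed orbit of the identity component $S$ of its stabilizer. The Lie algebra $\mathfrak s$ of $S$ contains $J(z)$, so $r=\dim\mathfrak s$ is positive. Each nonzero element of $\bigwedge^r\mathfrak s$ normalizes the invariant volume on this orbit. Let $\pm e$ be the two elements for which the total volume is $1$.

The vector $e\otimes e$ lies in $\bigoplus_i(\bigwedge^i\g)^{\otimes2}$ and depends measurably and equivariantly on $\zeta(z)$. It is therefore a trajectory for the walk $\hat\Omega$. By Lemma \ref{l:fibered} and Corollary \ref{c:expand}(b), it is fixed by $G$. So $\mathfrak s$ is a nonzero ideal, $S=G$, and $\zeta(z)=m$.
\end{proof}

\section{Recurrence and equidistribution of trajectories}\label{s:rec}

\emph{We show that trajectories stay away from infinity and from one another, with uniform bounds. Together with Theorem \ref{t:class}, this forces distinct trajectories to equidistribute.}

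\subsection{Height functions}

\emph{We use a logarithmic form of the functions of \cite{EMM,EM}.}

Let $\CC_0$ be the cone formed by the decomposable vectors of the spaces $\bigwedge^r\g$, $0<r<d$. It is closed. Since $\g$ is simple, it contains no nonzero fixed vector.

\begin{lem}\label{l:height}
For every compact set $Q\subset G$ there is a continuous proper function $f:X\to[0,\infty)$ with the following properties.
\begin{itemize}
\item[a)] For all $g\in G$ and $x\in X$, $|f(gx)-f(x)|\le d\log\|g\|$.
\item[b)] To each $x$ one can attach, in a Borel way, at most $d$ nonzero vectors $v_i\in\CC_0$ such that
$$f(gx)\le\max\Bigl(0,\ f(x)-\min_i\log\frac{\|gv_i\|}{\|v_i\|}\Bigr)\qquad\text{for all }g\in Q.$$
\end{itemize}
\end{lem}

\begin{proof}
If $X$ is compact, take $f=0$. Otherwise, set $\delta=d\max_{g\in Q}\log\|g\|$.

Suppose first that $G$ has real rank one. Attach to each parabolic point of $\Lambda$, equivariantly and up to sign, a generator of the top exterior power of the Lie algebra of its horospherical subgroup. Let $\mathcal D$ be the set of these vectors. For small $\rho$, the conditions $\|hv\|\le\rho$ on $h\in G$, for $\pm v\in\mathcal D$, define disjoint horoballs whose complement is relatively compact modulo $\Lambda$ \cite{GR}. Take
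$$f(h\Lambda)=\max\bigl(0,\ \log\rho-\delta-\log\min_{v\in\mathcal D}\|hv\|\bigr).$$
If $f(gh\Lambda)>0$ with $g\in Q$, the vector that realizes this value satisfies $\|hv\|\le\rho$. There is at most one such vector up to sign, and the lemma follows.

In higher rank, $\Lambda$ is arithmetic \cite{Ma}. Since $X$ is not compact, $\Lambda$ preserves a lattice $\g_\Z$ of covolume $1$ in $\g$, and the map $h\Lambda\mapsto h\g_\Z$ to the space of lattices is proper. For a primitive subgroup $\Delta$ of $h\g_\Z$ of rank $r\in[0,d]$ and covolume $\|\Delta\|$, set
$$F(\Delta)=-\log\|\Delta\|-(2\delta+1)\,r(d-r).$$
This is $0$ when $r=0$ or $r=d$. Let $f(h\Lambda)$ be the maximum of $F$. Then a) is clear, and $f$ is proper by Mahler's criterion.

Let $\Delta\ne\Delta'$ have the same rank $r$. Their intersection and the saturation $\Delta''$ of their sum have ranks $r-j$ and $r+j$, with $j\ge1$. The inequality $\|\Delta\cap\Delta'\|\,\|\Delta''\|\le\|\Delta\|\,\|\Delta'\|$ gives
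$$2f(h\Lambda)\ge F(\Delta\cap\Delta')+F(\Delta'')\ge F(\Delta)+F(\Delta')+2(2\delta+1).$$
So in each rank at most one subgroup satisfies $F(\Delta)\ge f(h\Lambda)-2\delta$. For $g\in Q$, the maximum that defines $f(gh\Lambda)$ is attained at the image of one of these subgroups. Take for the $v_i$ the exterior products of bases of those of rank $0<r<d$.
\end{proof}

\subsection{Uniform recurrence}

\emph{Stationarity converts the expansion of vectors into bounds that hold for all trajectories at once.}

\begin{prop}\label{p:rec}
Let $\varepsilon>0$.
\begin{itemize}
\item[a)] There is a compact set $K\subset X$ such that every trajectory $x$ in $X$ satisfies $\PP(x\notin K)\le\varepsilon$.
\item[b)] There is $\rho>0$ such that any two trajectories $x,x'$ in $X$ that are almost surely distinct satisfy $\PP(\dist(x,x')\le\rho)\le\varepsilon$.
\end{itemize}
\end{prop}

The proof uses the following lemma.

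\begin{lem}\label{l:cob}
Let $\varphi:\Omega\to[0,\infty)$ be measurable, with $|\varphi\circ T^n-\varphi|\le Cn$. Suppose that $\varphi\circ T^n\le\max(0,\varphi-\kappa n)$ outside a set of measure $\delta$. Then $\PP(\varphi\ge\kappa n)\le(1+C/\kappa)\delta$.
\end{lem}

\begin{proof}
The function $\varphi\circ T^n-\varphi$ is a bounded coboundary, so its integral is $0$. Outside the exceptional set it is nonpositive, and it is at most $-\kappa n$ where $\varphi\ge\kappa n$. Hence $0\le Cn\delta-\kappa n(\PP(\varphi\ge\kappa n)-\delta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:rec}]
Fix $C$ such that $\|g_{0,n}\|\le e^{Cn}$ for all $n\ge1$. Let $\delta>0$. Choose $n$ so large that Corollary \ref{c:expand}(a) holds for $\CC_0$ with error $\delta$, and that $e^{\kappa n/2}\ge4$. The constants $C$ and $\kappa$ do not depend on $\delta$. Let $Q$ be a compact set containing the identity and all the values of $g_{0,n}$.

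a) Let $f$ be given by Lemma \ref{l:height}. The vectors $v_i$ attached to $x$ are $\FF$-measurable. Outside a set of measure $d\delta$, they are all expanded by a factor at least $e^{\kappa n}$. Lemma \ref{l:cob}, applied to $f(x)$, gives
$$\PP(f(x)\ge\kappa n)\le(1+dC/\kappa)\,d\delta.$$
Take $\delta$ small and $K=\{f\le\kappa n\}$.

b) Let $K$ be given by a) with error $\delta$. Choose $\rho_1>0$ with the following property. If $y\in K$ and $\dist(y,y')\le\rho_1$, then $y'=\exp(w)y$ for a unique small vector $w$, and $\dist(gy,gy')$ is within a factor $2$ of $\|gw\|$ for every $g\in Q$. Set $\rho_0=\rho_1e^{-Cn}$ and
$$\varphi=\max\bigl(0,\ \log(\rho_0/\dist(x,x'))\bigr).$$
Then $|\varphi\circ T^n-\varphi|\le Cn$.

If $\dist(x,x')>\rho_1$, then $\varphi\circ T^n=0$. If $\dist(x,x')\le\rho_1$ and $x\in K$, the displacement $w$ is $\FF$-measurable and lies in $\g\subset\CC_0$. Outside a set of measure $\delta$ it is expanded by $e^{\kappa n}$, and then the distance is multiplied by at least $e^{\kappa n/2}$.

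So $\varphi\circ T^n\le\max(0,\varphi-\kappa n/2)$ outside a set of measure $2\delta$. Lemma \ref{l:cob} gives $\PP(\varphi\ge\kappa n/2)\le2(1+2C/\kappa)\delta$. Take $\delta$ small and $\rho=\rho_0e^{-\kappa n/2}$.
\end{proof}

\subsection{Distinct trajectories equidistribute}

\emph{We pass to a weak limit and apply the classification.}

\begin{thm}\label{t:traj}
Let $x^1,x^2,\dots$ be trajectories in $X$ that are almost surely pairwise distinct. For every $\Phi\in L^1(\Omega;C_0(X))$,
$$\int\Phi_\omega(x^j(\omega))\,d\PP(\omega)\longrightarrow\int m(\Phi_\omega)\,d\PP(\omega).$$
\end{thm}

\begin{proof}
The left sides define positive functionals of norm at most $1$ on the separable space $L^1(\Omega;C_0(X))$. Consider a weak-* limit along a subsequence. It has the form $\Phi\mapsto\int\nu_\omega(\Phi_\omega)\,d\PP$, where $(\nu_\omega)$ is a measurable family of measures of mass at most $1$. We must show that $\nu_\omega=m$.

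Each functional takes the same value at $\Phi$ and at $\EE(\Phi\mid\FF)$, so $(\nu_\omega)$ is $\FF$-measurable. Each functional also takes the same value at $\Phi$ and at $\omega\mapsto\Phi_{T\omega}\circ g(\omega)$, so $\nu_{T\omega}=g(\omega)_*\nu_\omega$. By Proposition \ref{p:rec}(a), $\nu_\omega$ almost surely has mass $1$. The family is thus adapted.

Let $\varepsilon>0$, and let $\rho$ be given by Proposition \ref{p:rec}(b). Let $\psi\in C_c(X\times X)$ take values in $[0,1]$ and vanish where $\dist\ge\rho$. Along the subsequence,
$$\int(\nu_\omega\otimes\nu_\omega)(\psi)\,d\PP=\lim_i\lim_j\int\psi(x^i,x^j)\,d\PP\le\varepsilon.$$
Hence $\nu_\omega\otimes\nu_\omega$ almost surely gives zero mass to the diagonal, that is, $\nu_\omega$ is non-atomic. Theorem \ref{t:class} applies.
\end{proof}

\section{From invariant measures to walks}\label{s:meas}

\emph{We realize all the measures $\mu_j$ as trajectories of a single non-degenerate walk.}

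\subsection{Construction of the walk}

We keep the notation of Theorem \ref{t:main}. Let $\tilde\mu$ be the joining of the measures $\mu_j$ that is relatively independent over $\mu$. It is an $a$-invariant probability measure on $G/\Gamma\times X^{\N}$. We write the points of this space as $z=(z^0,z^1,z^2,\dots)$, so that $(z^0,z^j)$ has law $\mu_j$.

Let $\tau$ be the normalized Haar measure on a nonempty bounded open subset of $U$. Let $\Omega$ be the space of pairs $(z,(u_n)_{n\in\Z})$, with the measure $\tilde\mu\otimes\tau^{\otimes\Z}$ and the map $T(z,(u_n))=(az,(u_{n+1}))$. Set
$$\xi=\cdots(a^{-2}u_2a^2)(a^{-1}u_1a)\,u_0,\qquad y=(y^0,y^1,\dots)=\xi^{-1}z.$$
The product converges and is bounded, because conjugation by $a^{-1}$ contracts $U$. The law of $\xi$ is absolutely continuous, because $u_0$ is independent of the other factors. One has
$$g=(\xi\circ T)^{-1}a\xi=au_0,\qquad y\circ T=gy.$$
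Let $\FF$ be generated by $y$ and the $u_n$ with $n<0$. Then $\FF_1$ is generated by $\FF$ and $u_0$. We have thus defined a walk with memory, and the $y^j$ are trajectories.

\begin{prop}\label{p:nondeg}
This walk is non-degenerate.
\end{prop}

\begin{proof}
Let $\FF^k$ be generated by $y^0,\dots,y^k$ and the $u_n$ with $n<0$. Call a measure on $U$ \emph{diffuse} if it gives zero mass to every proper algebraic subset.

\smallskip
\emph{Step 1: the law of $\xi$ given $\FF^0$ is diffuse.} The $u_n$ with $n<0$ are independent of $(z,\xi)$, so this is the law of $\xi$ given $y^0$.

Cut $G/\Gamma$ into countably many Borel pieces, each contained in a flow box. Write $z^0=vt$, where $v\in U$ and $t$ is the base point of the plaque. We regard $t$ as recording the piece as well. By assumption, the law $\mu_t$ of $v$ given $t$ is diffuse.

Set $r=\xi^{-1}v$. The variable $\xi$ is independent of $(t,v)$ and has an absolutely continuous law. So, given $t$, the law of $(v,r)$ is absolutely continuous with respect to the product of $\mu_t$ and the Haar measure. Given $(t,r)$, the law of $v$ is therefore diffuse, and so is that of $\xi=vr^{-1}$.

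Since $y^0=rt$ is a function of $(t,r)$, the law of $\xi$ given $y^0$ is an average of diffuse measures. Hence it is diffuse.

\smallskip
\emph{Step 2: the other coordinates carry no information on $\xi$.} Fix $k$. The pair $(y^0,y^j)$ lies in $Y_j$, whose fibers over $G/\Gamma$ are countable. So $(y^1,\dots,y^k)$ lies in a countable set that depends only on $y^0$. Enumerate this set in a Borel way.

For $n\ge0$, the $\sigma$-algebra $\FF^0_n=T^{-n}\FF^0$ is generated by $\FF^0$ and $u_0,\dots,u_{n-1}$. Let $p_n(i)$ be the probability, given $\FF^0_n$, that $(y^1,\dots,y^k)$ is the $i$-th point of the set. For each $i$, the sequence $(p_n(i))_n$ is a martingale.

Now $y\circ T^n=g_{0,n}y$, and $g_{0,n}$ is $\FF^0_n$-measurable. So the numbers $p_n(i)$ are, up to order, the numbers $p_0(i)\circ T^n$. It follows that
$$\EE\sum_i\bigl(p_n(i)-p_0(i)\bigr)^2=\EE\sum_ip_n(i)^2-\EE\sum_ip_0(i)^2=0.$$
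Thus, given $\FF^0$, the point $(y^1,\dots,y^k)$ is independent of $(u_n)_{n\ge0}$, and hence of $\xi$. The law of $\xi$ given $\FF^k$ therefore equals its law given $\FF^0$. By martingale convergence, the same is true of its law given $\FF=\bigvee_k\FF^k$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{t:main}]
The orbits $Y_j$ are disjoint and $(y^0,y^j)\in Y_j$. So the trajectories $y^j$, $j\ge1$, are pairwise distinct. Let $\varphi\in C_c(G/\Gamma\times X)$, and set $\Phi_\omega(x)=\varphi(z^0,\xi x)$. Then $\Phi_\omega(y^j)=\varphi(z^0,z^j)$. By Proposition \ref{p:nondeg}, Theorem \ref{t:traj} and the invariance of $m$,
$$\mu_j(\varphi)=\int\Phi_\omega(y^j)\,d\PP\longrightarrow\int m(\Phi_\omega)\,d\PP=(\mu\otimes m)(\varphi).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sl2}]
Here $U=\R$, and we must check that the conditional measures $\mu^U_x$ along $U$ have no atoms. By \cite[Thm.~7.6]{EL}, the entropy assumption implies that $\mu^U_x$ has infinite mass for almost every $x$.

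Set $F(x)=\mu^U_x(\{0\})/\mu_x^U([-1,1])$. By invariance of $\mu$,
$$F(a^{-n}x)=\mu^U_x(\{0\})/\mu_x^U([-e^n,e^n]),$$
which tends to $0$. By Poincar\'e recurrence, $F=0$ almost everywhere. So almost no point is an atom of its own conditional measure, and $\mu$ is non-degenerate. Apply Theorem \ref{t:main} with $\Gamma=\Lambda$.
\end{proof}

\section{Applications}\label{s:app}

\emph{We deduce the two corollaries from Theorem \ref{t:sl2}. From now on $G=\SL_2(\R)$.}

\subsection{Adelic translates}

\begin{proof}[Proof of Corollary \ref{c:adelic}]
By density, we may assume that $\varphi$ and $\psi$ are invariant under a compact open subgroup $O$ of $\SL_2(\A_f)$. By strong approximation, $G$ acts transitively on $O'\backslash Z$ for every compact open subgroup $O'$. In particular $X=O\backslash Z$ is the quotient of $G$ by a lattice.

The space $Z$ is an inverse limit of finite covers of $X$, so projection to $X$ preserves entropy. The image $\bar\mu$ of $\mu$ in $X$ thus satisfies the assumption of Theorem \ref{t:sl2}.

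For $h\in\SL_2(\A_f)$, the map $z\mapsto(Oz,Ohz)$ factors through $(O\cap h^{-1}Oh)\backslash Z$. Its image is therefore a Hecke correspondence $Y_h$, and it sends $\mu$ to an $a$-invariant measure on $Y_h$ with first marginal $\bar\mu$.

Since $\SL_2(\A_f)$ acts freely on $Z$, the set $Y_h$ determines the compact set $OhO$. So every sequence $h_j\to\infty$ has a subsequence along which the $Y_{h_j}$ are distinct. Theorem \ref{t:sl2} gives the limit.
\end{proof}

\subsection{Continued fractions}

Let $\Lambda=\SL_2(\Z)$, $a_t=\diag(e^{t/2},e^{-t/2})$ and
$$u(\alpha)=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix},\qquad x_\alpha=u(\alpha)\Lambda .$$
Let $A_\alpha\subset X$ be the set of accumulation points of $a_tx_\alpha$ as $t\to+\infty$. We use two consequences of the classical coding of the geodesic flow by continued fractions \cite{Se}, \cite[\S9.6]{EW}.
\begin{itemize}
\item[(F1)] If $\alpha$ has bounded partial quotients, the forward orbit of $x_\alpha$ is bounded. The topological entropy of $a$ on $A_\alpha$ is then positive if and only if the number of blocks of length $k$ in the continued fraction of $\alpha$ grows exponentially.
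\item[(F2)] For every finite word there is a nonempty open set $W\subset X$ such that the word occurs infinitely often in the continued fraction of each irrational $\beta$ with $A_\beta\cap W\ne\emptyset$.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{c:dioph}]
We first bound the dimension of $\mathcal E$. Let $\varepsilon>0$. For each $\alpha\in\mathcal E$ there are $k\ge1$ and a set $\mathcal W$ of at most $e^{\varepsilon k}$ words of length $k$, such that the expansion of the fractional part of $\alpha$ is a concatenation of words of $\mathcal W$. For a given $\mathcal W$, these fractional parts are covered, for every $j$, by $e^{\varepsilon jk}$ intervals of length at most $2^{1-jk}$. They thus form a set of dimension at most $\varepsilon/\log2$. There are countably many sets $\mathcal W$ and $\varepsilon$ is arbitrary, so $\dim\mathcal E=0$.

\smallskip
b) By (F1) and the variational principle, $A_\alpha$ carries an ergodic $a$-invariant probability measure $\mu$ of positive entropy. For $\beta=(p\alpha+r)/s$, set
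$$\gamma=(ps)^{-1/2}\begin{pmatrix}s&r\\0&p\end{pmatrix},\qquad\text{so that}\qquad u(\alpha)\gamma=a_{\log(s/p)}\,u(\beta).$$
The pair $(x_\alpha,\,a_{\log(s/p)}x_\beta)$ lies in the Hecke correspondence $Y=G\cdot(\Lambda,\gamma\Lambda)$. Since $\gcd(p,r,s)=1$, different values of $ps$ give different correspondences.

As $Y$ is a finite cover of $X$, the forward orbit of this pair is bounded. Its set of accumulation points is a compact invariant subset of $Y\cap(A_\alpha\times A_\beta)$ that projects onto $A_\alpha$. So $\mu$ lifts to an $a$-invariant probability measure on $Y$ whose second marginal is carried by $A_\beta$.

Suppose that some word occurs only finitely often in the expansions of numbers $\beta_j$ with $p_js_j\to\infty$. By (F2), the second marginals of the corresponding lifts all give zero mass to one nonempty open set $W$. By Theorem \ref{t:sl2}, a subsequence of these marginals converges to $m$. This is impossible, since $m(W)>0$.

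\smallskip
a) One has $c(\beta)\le ps\,c(\alpha)$, so there is nothing to prove if $c(\alpha)=0$. Otherwise, apply b) to the word with the single letter $N$. It gives $c(\beta)\le1/N$ for all large $ps$.

\smallskip
c) If $q=n_kq'$, then $q\,|q|_D\,\|q\alpha\|\le q'\|q'n_k\alpha\|$. The lower limit in c) is therefore at most $c(n_k\alpha)$ for every $k$. By a), it is $0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBEK} D. Badziahin, Y. Bugeaud, M. Einsiedler, D. Kleinbock, \emph{On the complexity of a putative counterexample to the $p$-adic Littlewood conjecture}, Compos. Math. 151 (2015).

\bibitem{BH} T. B\'enard, W. He, \emph{Effective equidistribution of random walks on simple homogeneous spaces}, arXiv:2511.13512.

\bibitem{BQ} Y. Benoist, J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011). English translation by B. Weiss, arXiv:1610.05912.

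\bibitem{BRH} A. Brown, F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).

\bibitem{COU} L. Clozel, H. Oh, E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).

\bibitem{EFS} M. Einsiedler, L. Fishman, U. Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. 21 (2011).

\bibitem{EK} M. Einsiedler, D. Kleinbock, \emph{Measure rigidity and $p$-adic Littlewood-type problems}, Compos. Math. 143 (2007).

\bibitem{EL} M. Einsiedler, E. Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, Clay Math. Proc. 10 (2010).

\bibitem{EW} M. Einsiedler, T. Ward, \emph{Ergodic theory with a view towards number theory}, Springer, 2011.

\bibitem{EsL} A. Eskin, E. Lindenstrauss, \emph{Random walks on locally homogeneous spaces}, preprint, 2018.

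\bibitem{EM} A. Eskin, G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random walks and geometry, de Gruyter, 2004.

\bibitem{EMM} A. Eskin, G. Margulis, S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem{GR} H. Garland, M. S. Raghunathan, \emph{Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups}, Ann. of Math. 92 (1970).

\bibitem{JR} A. Johnson, D. Rudolph, \emph{Convergence under $\times_q$ of $\times_p$ invariant measures on the circle}, Adv. Math. 115 (1995).

\bibitem{L} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).

\bibitem{Ma} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{dMT} B. de Mathan, O. Teuli\'e, \emph{Probl\`emes diophantiens simultan\'es}, Monatsh. Math. 143 (2004).

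\bibitem{McM} C. McMullen, \emph{Uniformly Diophantine numbers in a fixed real quadratic field}, Compos. Math. 145 (2009).

\bibitem{R} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem{Se} C. Series, \emph{The modular surface and continued fractions}, J. London Math. Soc. 31 (1985).

\bibitem{So} O. Solan, \emph{Critical exponent gap and leafwise dimension}, arXiv:2404.00700.

\end{thebibliography}

\end{document}
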